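# Derivation of the Vlasov–Navier–Stokes system from rigid spheres in a viscous fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ rigid spheres with radius and mass of order $1/N$, coupled by no-slip conditions to a three-dimensional Navier–Stokes fluid. For well-prepared initial configurations, we prove that every finite-energy weak solution converges to the solution of the Vlasov–Navier–Stokes system. The convergence has an algebraic rate and holds as long as the limit is regular. Well-prepared configurations exist for every bounded, compactly supported phase-space density: with high probability it suffices to relocate $N^{0.94}$ points of an independent sample. The same method derives the kinetic Vlasov–Stokes system.

## 1. The problem and the results

### 1.1 The two models

Let $\kappa=1$ (Navier–Stokes) or $\kappa=0$ (steady Stokes), and let $g\in\mathbb R^3$. Consider homogeneous balls $B_i=B(X_i,R)$, $1\le i\le N$, with $6\pi NR=1$ and mass $m=N^{-1}+\kappa|B_i|$. The microscopic system is

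$$
\begin{gathered}
\kappa(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla p=0,\quad \operatorname{div}u=0\quad\text{in }\mathbb R^3\setminus\textstyle\bigcup_iB_i,\\
u=V_i+\Omega_i\times(x-X_i)\ \text{ in }B_i,\qquad \dot X_i=V_i,\\
m\dot V_i=\frac gN+\int_{\partial B_i}\Sigma n,\qquad \tfrac25mR^2\dot\Omega_i=\int_{\partial B_i}(x-X_i)\times\Sigma n .
\end{gathered}\tag{1.1}
$$

Here $\Sigma=2Du-pI$, and $D$ is the symmetric gradient. The expected limit is

$$
\begin{gathered}
\partial_tf+v\cdot\nabla_xf+\operatorname{div}_v\big((g+\bar u-v)f\big)=0,\\
\kappa(\partial_t\bar u+\bar u\cdot\nabla\bar u)-\Delta\bar u+\nabla\bar p=F:=\int(v-\bar u)f\,dv,\qquad\operatorname{div}\bar u=0 .
\end{gathered}\tag{1.2}
$$

### 1.2 Previous results

Deriving (1.2) from (1.1) is a long-standing open problem; see the introduction of [13]. The best results I know of are the following.

* For prescribed particle positions and velocities, the Brinkman force $F$ was derived in [1, 5, 6].
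* System (1.2) has been obtained from Boltzmann mixtures [2, 19]. Its versions with and without diffusion have been obtained from stochastic particle models in which a mollified drag law is postulated [8, 11].
* For (1.1) with $\kappa=1$, Bravin, Feireisl, Roy and Zarnescu [4] treat particles so heavy that they are motionless in the limit, and clouds too small to affect the fluid. Neither limit contains a kinetic equation.
* For $\kappa=0$, Höfer and Schubert [14] derive (1.2) perturbatively, when particle inertia tends to zero. Höfer, Mecherbet and Schubert [13] have the only non-perturbative result. It concerns $\kappa=0$, non-rotating spheres, monokinetic data $f_0=\rho_0(x)\delta_{w_0(x)}(v)$, and a short time that need not reach the lifespan of the limit.

The results below allow fluid inertia, rotation, general velocity distributions, and any time interval on which the limit is regular.

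### 1.3 Statements

Fix $T>0$ and a **regular solution** of (1.2) on $[0,T]$. This means:

* $\bar u\in W^{1,\infty}((0,T)\times\mathbb R^3)\cap L^\infty(0,T;\dot H^1)$, and also $\bar u\in H^1(0,T;L^2)$ if $\kappa=1$.
* $f(t)$ is the image of a compactly supported probability measure $f_0$ under the flow $\mathsf Z_t=(\mathsf X_t,\mathsf V_t)$ of $\dot x=v$, $\dot v=g+\bar u(t,x)-v$.
* The density $\rho=\int f\,dv$ is bounded.

Given initial data $z_i=(X_i(0),V_i(0))$, set

$$(\bar X_i,\bar V_i)=\mathsf Z_t(z_i),\qquad a_i=\bar V_i-\bar u(t,\bar X_i),\qquad d_{ij}=|\bar X_i-\bar X_j|,$$

$$S_i=1+\frac1N\sum_{j\ne i}d_{ij}^{-7/3},\qquad \bar\rho_N=\frac1N\sum_j\delta_{\bar X_j},\qquad G=\frac1N\sum_ja_j\delta_{\bar X_j}-F .$$

These quantities involve only the initial data and the limit solution. Let

$$N^{-8/15}\le\varepsilon\le N^{-1/3},\qquad d=\varepsilon\log N,\qquad \ell=\varepsilon^{3/4}.$$

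We call the data **$(\varepsilon,K)$-prepared** if the following hold.

* **(H0)** $|z_i|\le K$, $\ \frac1N\sum_iR^2|\Omega_i(0)|^2\le K\varepsilon$, and, if $\kappa=1$, $\|u(0)-\bar u(0)\|_2\le K\varepsilon$.
* **(H1)** $d_{ij}(t)\ge d$ for $i\ne j$ and $t\le T$.
* **(H2)** $\int_0^TS_i\,dt\le K$ for every $i$.
* **(H3)** For $t\le T$ and $\ell^2/2\le\sigma\le1$,
$$\|e^{\sigma\Delta}(\bar\rho_N-\rho)(t)\|_\infty+\|e^{\sigma\Delta}G(t)\|_\infty\le\frac{\varepsilon}{\sigma\log^2N}.$$

**Theorem 1.** There are $C$ and $N_0$, depending only on $K,T,g$ and the regular solution, with the following property. For $N\ge N_0$, every weak solution of (1.1) with $(\varepsilon,K)$-prepared data is free of contacts on $[0,T]$ and satisfies

$$\max_i\sup_{t\le T}\big(|X_i-\bar X_i|+|V_i-\bar V_i|\big)+\|u-\bar u\|_{L^2(0,T;L^6)}^2\le C\varepsilon .$$

If $\kappa=1$, then also

$$\|u-\bar u\|_{L^2(0,T;L^2)}+\|u-\bar u\|^2_{L^\infty(0,T;L^2)}\le C\varepsilon .$$

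Since $\mathsf Z_t$ is Lipschitz, the empirical measure $f_N=\frac1N\sum_i\delta_{(X_i,V_i)}$ therefore satisfies $W_1(f_N(t),f(t))\le C\varepsilon+CW_1(f_N(0),f_0)$.

**Theorem 2.** Suppose also that $f_0\in L^\infty$, and let $\varepsilon=N^{-8/15}$. Draw $N$ independent points with law $f_0$. With probability tending to one, at most $N^{0.94}$ of them can be relocated so that the resulting configuration, with zero spins and a suitable $u(0)$, is $(\varepsilon,K)$-prepared. Here $K$ is independent of $N$. For these data,

$$\sup_{t\le T}W_1(f_N(t),f(t))\le CN^{-1/9}.$$

Thus every regular solution with bounded $f_0$ is a limit of the exact fluid–solid dynamics.

**Scope.** The preparation depends on the limit solution and on $T$. I do not prove convergence for unmodified independent samples. For those one expects of order $N^2R^2\sim1$ near-collisions, which would require a lubrication analysis. In the monokinetic case, (H3) asks for more accurate sampling than [13] does, so Theorem 1 does not contain that result.

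### 1.4 Method

The starting point is the argument of Gérard-Varet and Höfer [9] for Einstein's viscosity formula. They correct a test function near the particles, and use duality to multiply an energy-size error by a second small factor. They also treat the few particles with close neighbours separately.

Here the energy error is $\sqrt\varepsilon$, far larger than the separation $d$. We construct dual test functions whose correction also costs $\sqrt\varepsilon$, as in the Aubin–Nitsche argument. This locates every particle to accuracy $\varepsilon\ll d$, which excludes collisions. The splitting into good and bad particles, applied to whole trajectories, gives Theorem 2.

Other borrowed ideas are truncated Stokes correctors [1, 6], relative energy and the exact drag identity (2.7) from [14], time averaging of close encounters [12], and comparison of particles with limit characteristics [3, 10].

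## 2. Preliminaries

Throughout, $N$ is large, and $A\lesssim B$ means $A\le CB$ with $C$ as in Theorem 1. The pairing on $\mathbb R^3$ is $\langle\cdot,\cdot\rangle$, and $\mathbb P$ is the Leray projector.

### 2.1 Weak solutions

For $\kappa=1$ we use the usual finite-energy solutions; see [7, 15, 16] for their construction. Only the following properties are needed, and only before the first contact.

The field $u\in C_w([0,T];L^2)\cap L^2(0,T;H^1)$ is divergence-free and rigid on the balls. In particular, each $V_i$ is continuous.

A *test field* on $[0,t]$ is a divergence-free $\varphi\in H^1(0,t;L^2)\cap L^\infty(0,t;H^1)$ that equals a constant vector $b_j(s)$ on each $B_j(s)$, with $b_j\in H^1(0,t)$. For every test field,

$$
\Big[\kappa\langle u,\varphi\rangle+\frac1N\sum_jV_j\cdot b_j\Big]_0^t=\int_0^t\Big\{\kappa\langle u,\partial_s\varphi\rangle+\langle\kappa u\otimes u-\nabla u,\nabla\varphi\rangle+\frac1N\sum_j(V_j\cdot\dot b_j+g\cdot b_j)\Big\}ds.\tag{2.1}
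$$

In the absence of contact, this follows by density from the formulation with smooth test fields. Finally,

$$
\Big[\frac\kappa2\|u\|_2^2+\frac1{2N}\sum_j\big(|V_j|^2+\tfrac25R^2|\Omega_j|^2\big)\Big]_0^t+\int_0^t\|\nabla u\|_2^2\le\int_0^t\frac1N\sum_jg\cdot V_j.\tag{2.2}
$$

For $\kappa=0$, (1.1) is an ODE until contact, and $u(t)\in\dot H^1$. Then (2.1) and (2.2) hold with the $\kappa$-terms omitted, and $\varphi\in L^2(0,t;\dot H^1)$ suffices.

### 2.2 Bootstrap and scales

Put

$$y_j=V_j-\bar V_j,\qquad \eta(t)=\sup_{s\le t}\max_j\big(|X_j-\bar X_j|+|y_j|\big)(s).$$

The function $\eta$ is continuous and $\eta(0)=0$. Let $T_*\le T$ be the largest time with $\eta(T_*)\le d/4$. Until the end of Section 6 we work on $[0,T_*]$. There all positions and velocities are bounded, and $|X_i-X_j|\ge d_{ij}/2$.

We will use

$$N^{-1}\le\varepsilon^{15/8},\qquad \ell^{4/3}=\varepsilon,\qquad R\ll\varepsilon\ll d\ll\ell\ll\sqrt\varepsilon .$$

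Define the uniformly Lipschitz radii

$$\ell_i(t)=\tfrac18\min\{\ell,\ \min_{j\ne i}d_{ij}(t)\}\ \ge d/8 .$$

For $i\ne j$, the balls $B(X_i,\ell_i)$ and $B(X_j,\ell_j)$ are at distance at least $d_{ij}/4$.

Set $d_{ii}=0$. Since $N^{-1}\ell^{-7/3}\le1$, we have $\frac1N\sum_j(\ell+d_{ij})^{-7/3}\le S_i$. With Hölder's inequality this gives

$$
\frac1N\sum_{j\ne i}d_{ij}^{-2}+\frac1N\sum_j(\ell+d_{ij})^{-2}\lesssim S_i^{6/7},\qquad \frac1{N\ell_i}+\frac1N\sum_j\frac{\ell^2}{(\ell+d_{ij})^3}\lesssim\varepsilon S_i.\tag{2.3}
$$

The functions $d_{ij}$ are bounded and uniformly Lipschitz. Integrating near a minimum gives $(\min_td_{ij})^{-4/3}\lesssim\int_0^Td_{ij}^{-7/3}dt$. Hence, by (H2),

$$\frac1N\sum_{j\ne i}d_{ij}(t)^{-4/3}\lesssim1\quad\text{for all }i,t.\tag{2.4}$$

### 2.3 Kernels and correctors

The kernel $\Gamma(\sigma,x)$ of $e^{\sigma\Delta}\mathbb P$ satisfies the classical bounds [17]

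$$|\nabla^k\Gamma(\sigma,x)|\le C_k(\sqrt\sigma+|x|)^{-3-k}.\tag{2.5}$$

The heat kernel $\mathcal G_\sigma$ satisfies the same bounds. The Oseen tensor is

$$\Phi(x)=\int_0^\infty\Gamma(\sigma,x)\,d\sigma=\frac1{8\pi}\Big(\frac I{|x|}+\frac{x\otimes x}{|x|^3}\Big).$$

Fix a smooth radial cutoff $\chi$, equal to $1$ on $B(0,\frac12)$ and supported in $B(0,1)$. Let $h(x)=\frac{3R}{4|x|}-\frac{R^3}{4|x|^3}$ for $|x|\ge R$, and $h=\frac12$ otherwise. Then $\operatorname{curl}(h\,a\times x)$ is the Stokes flow of a sphere translating with velocity $a$.

For $\lambda\ge4R$, define $W_\lambda(x)a=\operatorname{curl}\big(\chi(x/\lambda)h(x)\,a\times x\big)$. This field is Lipschitz, is supported in $B(0,\lambda)$, equals $a$ on $B(0,R)$, and satisfies

$$|\nabla^kW_\lambda|\lesssim R(R+|x|)^{-1-k},\qquad k=0,1.\tag{2.6}$$

**Lemma 3.** There is a smooth, even, symmetric matrix field $\mu_\lambda$, supported in $\{\lambda/2\le|x|\le\lambda\}$, with

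$$|\nabla^k\mu_\lambda|\le C_k\lambda^{-3-k},\qquad\int\mu_\lambda=I,\qquad\int\Phi\mu_\lambda=0 .$$

If $w\in H^1_{loc}$ is divergence-free and equals $b+\Omega\times x$ on $B(0,R)$, then

$$\langle\nabla w,\nabla(W_\lambda a)\rangle=\frac1N\,a\cdot\Big(b-\int\mu_\lambda w\Big).\tag{2.7}$$

*Proof.* Let $p=\frac{3R}2\frac{a\cdot x}{|x|^3}1_{|x|>R}$, and let $\mathsf s$ be the uniform probability measure on $\partial B(0,R)$. The traction on a translating sphere is the constant $-3a/(2R)$. Hence

$$-\Delta(W_\lambda a)+\nabla\big(\chi(x/\lambda)p\big)=6\pi R\,(\mathsf s\,a-\mu_\lambda a),$$

where $\mu_\lambda$ collects the terms containing derivatives of the cutoff. Its support and bounds follow from the explicit formulas. It is even and symmetric by $O(3)$-equivariance.

Testing with $w$ gives (2.7), and constant $w$ gives $\int\mu_\lambda=I$. Finally, convolve the identity with $\Phi$ and evaluate at $0$. Since $W_\lambda(0)=I=6\pi R\int\Phi\,d\mathsf s$, we get $\int\Phi\mu_\lambda=0$. ∎

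We also need a correction at scale $R$. For a divergence-free $\phi$ on $B(0,2R)$, set

$$\mathcal A\phi(x)=\int_0^1\theta\,\phi(\theta x)\times x\,d\theta,\qquad \mathcal C\phi=\operatorname{curl}\big(\chi(x/2R)\mathcal A\phi\big).$$

Then $\operatorname{curl}\mathcal A\phi=\phi$. So $\mathcal C\phi$ is divergence-free, is supported in $B(0,2R)$, and equals $\phi$ on $B(0,R)$. For $2\le p\le\infty$, Minkowski's inequality gives, with norms on $B(0,2R)$,

$$R^{-1}\|\mathcal A\phi\|_p+\|\mathcal C\phi\|_p\lesssim\|\phi\|_p,\qquad\|\nabla\mathcal C\phi\|_p\lesssim\|\nabla\phi\|_p+R^{-1}\|\phi\|_p.\tag{2.8}$$

We write $\mathcal C_j$ for this operator centred at $X_j$, and $B_j^*=B(X_j,2R)$.

## 3. The energy estimate

### 3.1 An approximate solution

Let $\tilde a_j=\bar V_j-\bar u(t,X_j)$, so that $|\tilde a_j-a_j|\lesssim\eta$. Define

$$\zeta=\sum_j\Big(W_{\ell_j}(x-X_j)\tilde a_j-\mathcal C_j[\bar u-\bar u(t,X_j)]\Big),\qquad u^a=\bar u+\zeta,\qquad e=u-u^a .$$

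Then $u^a$ is a test field equal to $\bar V_j$ on $B_j$. Moreover $|\zeta|\lesssim\omega$, where

$$\omega=\sum_j\frac{R\,1_{B(X_j,\ell_j)}}{R+|x-X_j|}\le1,\qquad\|\omega\|_2^2\lesssim\frac\ell N\le\varepsilon^2,\qquad\|\omega\|_6^2\lesssim N^{-2/3}\le\varepsilon.\tag{3.1}$$

Let $\varphi$ be divergence-free and rigid on each $B_j$, with translation velocity $b_j$. Define the residual

$$\mathcal R(\varphi)=\kappa\langle\partial_tu^a+u^a\cdot\nabla u^a,\varphi\rangle+\langle\nabla u^a,\nabla\varphi\rangle-\frac1N\sum_ja_j\cdot b_j .$$

**Lemma 4.** Let $\nu=\frac1N\sum_j\mu_{\ell_j}(\cdot-X_j)\tilde a_j-F$. There is a matrix field $H$ with $|H|\lesssim\omega$ such that

$$\mathcal R(\varphi)=-\langle\nu,\varphi\rangle+\frac1N\sum_j(\tilde a_j-a_j)\cdot b_j+\langle H,\nabla\varphi\rangle.\tag{3.2}$$

*Proof.* The equation for $\bar u$ and (2.7) produce the first two terms. Three contributions remain.

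The viscous contribution of the $\mathcal C_j$ has the required form, because $|\nabla\mathcal C_j[\bar u-\bar u(t,X_j)]|\lesssim1_{B_j^*}\lesssim\omega$.

The convective contribution is the divergence of $u^a\otimes u^a-\bar u\otimes\bar u=O(\omega)$.

For the time derivative, write $\zeta=\operatorname{curl}\Xi$ with the potentials of §2.3. The functions $X_j,\ell_j,\tilde a_j$ are uniformly Lipschitz. So the time derivative of the potential of $W_{\ell_j}\tilde a_j$ is $O(\omega)$. That of the potential of the $\mathcal C_j$-term is $O(R)1_{B_j^*}$. Thus $\langle\partial_t\zeta,\varphi\rangle=\langle\partial_t\Xi,\operatorname{curl}\varphi\rangle$ with $|\partial_t\Xi|\lesssim\omega$. ∎

Since $\dot{\bar V}_j=g-a_j$, the pair $(u^a,\bar V)$ satisfies (2.1) with the additional term $\int_0^t\mathcal R(\varphi)$ on the right. Subtracting gives the **error identity**

$$
\begin{aligned}
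\Big[\kappa\langle e,\varphi\rangle+\frac1N\sum_jy_j\cdot b_j\Big]_0^t=\int_0^t\Big\{&\kappa\langle e,\partial_s\varphi\rangle+\kappa\langle e\otimes u^a+u^a\otimes e+e\otimes e,\nabla\varphi\rangle\\
&-\langle\nabla e,\nabla\varphi\rangle+\frac1N\sum_jy_j\cdot\dot b_j-\mathcal R(\varphi)\Big\}ds .
\end{aligned}\tag{3.3}
$$

Note that $y_j(0)=0$, and that $\|e(0)\|_2\lesssim\varepsilon$ if $\kappa=1$.

### 3.2 Consistency

Write

$$\nu=G+\pi,\qquad \pi=\frac1N\sum_j\pi_j,\qquad \pi_j=\mu_{\ell_j}(\cdot-X_j)\tilde a_j-a_j\delta_{\bar X_j}.$$

Each $\pi_j$ has bounded total variation and is supported in $B(\bar X_j,\ell)$. Since $\mu_\lambda$ is even with integral $I$, every affine $P$ satisfies

$$|\langle\pi_j,P\rangle|=|\tilde a_j\cdot P(X_j)-a_j\cdot P(\bar X_j)|\lesssim\eta\,(|P(\bar X_j)|+|\nabla P|).\tag{3.4}$$

Taylor's formula gives two bounds, with suprema over $B(\bar X_j,\ell)$:

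$$|\langle\pi_j,\phi\rangle|\lesssim\ell\sup(|\phi|+|\nabla\phi|),\qquad|\langle\pi_j,\phi\rangle|\lesssim\sup\big(\eta|\phi|+\eta|\nabla\phi|+\ell^2|\nabla^2\phi|\big).\tag{3.5}$$

Taking $\sigma=\varepsilon$ in (H3) gives

$$\|e^{\varepsilon\Delta}\bar\rho_N\|_\infty\lesssim1,\qquad\text{hence}\qquad\sum_j1_{B(\bar X_j,\sqrt\varepsilon)}\lesssim N\varepsilon^{3/2}.\tag{3.6}$$

**Lemma 5.** At each time,

$$\|G\|_{H^{-2}}\lesssim\varepsilon,\qquad\int_{\ell^2}^{T+1}\|e^{\sigma\Delta}\mathbb PG\|_\infty\,d\sigma\lesssim\varepsilon,\qquad\|\nu\|_{H^{-1}}^2\lesssim\frac\varepsilon N\sum_iS_i .$$

*Proof. First bound.* We have $\|G\|_{H^{-2}}^2=\int_0^\infty\sigma e^{-\sigma}n(\sigma)\,d\sigma$, where

$$n(\sigma)=\|e^{\sigma\Delta/2}G\|_2^2=\langle G,e^{\sigma\Delta}G\rangle$$

is nonincreasing. For $\sigma\le\varepsilon$, the inequality $\mathcal G_\sigma\le(\varepsilon/\sigma)^{3/2}\mathcal G_\varepsilon$ and (3.6) give $n(\sigma)\lesssim(\varepsilon/\sigma)^{3/2}$. For $\varepsilon\le\sigma\le2$, use (H3) on $|x|\le\log N$ and Gaussian decay outside. This gives $n(\sigma)\lesssim\varepsilon^2/(\sigma^2\log N)$. Integration proves the claim.

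*Second bound.* For $\sigma\ge1$ we have $\|e^{\sigma\Delta}\mathbb PG\|_\infty\lesssim\|G\|_{H^{-2}}\lesssim\varepsilon$. For $\ell^2\le\sigma\le1$,

$$e^{\sigma\Delta}\mathbb PG=e^{\Delta}\mathbb PG+\int_\sigma^1(\nabla\operatorname{div}-\Delta)e^{\tau\Delta}G\,d\tau,\qquad\|\nabla^2e^{\tau\Delta}G\|_\infty\lesssim\tau^{-1}\|e^{\tau\Delta/2}G\|_\infty .$$

Thus $\|e^{\sigma\Delta}\mathbb PG\|_\infty\lesssim\varepsilon+\varepsilon/(\sigma\log^2N)$, which suffices.

*Third bound.* Split the kernel $\int_0^\infty e^{-\sigma}\mathcal G_\sigma\,d\sigma$ of $(1-\Delta)^{-1}$ at $\sigma=\ell^2$ into $k_1+k_2$. By (2.5),

$$\|k_1\|_1\le\ell^2,\qquad 0\le k_1\lesssim\min(|x|^{-1},\ell^2|x|^{-3})\le\varepsilon|x|^{-7/3},\qquad|\nabla^kk_2|\lesssim(\ell+|x|)^{-1-k}.$$

Separating the terms containing $F$, the diagonal terms and the others gives

$$\langle\nu,k_1*\nu\rangle\lesssim\ell^2+\frac1{N^2}\sum_i\frac1{\ell_i}+\frac\varepsilon{N^2}\sum_{i\ne j}d_{ij}^{-7/3}.$$

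Next,

$$\langle\nu,k_2*\nu\rangle=\langle\pi,k_2*\pi\rangle+\langle2\pi+G,k_2*G\rangle .$$

The last term is $O(\varepsilon)$, since (H3) and the maximum principle give $\|k_2*G\|_\infty\lesssim\varepsilon$. Applying the first bound of (3.5) in both variables gives

$$\langle\pi,k_2*\pi\rangle\lesssim N^{-2}\sum_{i,j}\ell^2(\ell+d_{ij})^{-3}.$$

Now use (2.3). ∎

**Proposition 6.** We have

$$\kappa\sup_{t\le T_*}\|e\|_2^2+\int_0^{T_*}\|\nabla e\|_2^2\,dt\lesssim\varepsilon .$$

*Proof.* Let $\mathcal E=\frac\kappa2\|e\|_2^2+\frac1{2N}\sum_j(|y_j|^2+\frac25R^2|\Omega_j|^2)$. Then $\mathcal E(0)\lesssim\varepsilon$. Expand the squares, and use (2.2) together with (2.1) for $\varphi=u^a$. This yields

$$\mathcal E(t)+\int_0^t\|\nabla e\|_2^2\le\mathcal E(0)+\int_0^t\big\{\kappa\langle e\cdot\nabla e,u^a\rangle-\mathcal R(e)\big\}.$$

Since $u^a$ is bounded, the first term in braces is at most $C\kappa\|e\|_2\|\nabla e\|_2$.

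Since $\nu$ is supported in a fixed ball, $|\langle\nu,e\rangle|\lesssim\|\nu\|_{H^{-1}}\|\nabla e\|_2$. So (3.1) and (3.2) give

$$|\mathcal R(e)|\lesssim(\|\nu\|_{H^{-1}}+\varepsilon)\|\nabla e\|_2+d^2 .$$

Lemma 5, (H2), the bound $d^2\le\varepsilon$, and the inequalities of Young and Gronwall finish the proof. ∎

### 3.3 The drag law

Define $E_i(s)=\int\mu_\varepsilon(x-X_i)e(s,x)\,dx$.

**Lemma 7.** For every $i$ and $t\le T_*$,

$$\Big|y_i(t)-\int_0^tE_i\,ds\Big|\lesssim\varepsilon+\int_0^t\eta\,ds .$$

*Proof.* For a unit vector $\xi$, use $\varphi=NW_\varepsilon(x-X_i)\xi$ in (3.3). Here $b_i=N\xi$ and $b_j=0$ for $j\ne i$. By (2.7),

$$\langle\nabla e,\nabla\varphi\rangle=\xi\cdot(y_i-E_i).$$

By (2.6), $\|\varphi\|_2\lesssim\sqrt\varepsilon$ and $|\partial_s\varphi|+|\nabla\varphi|\lesssim|x-X_i|^{-2}1_{B(X_i,\varepsilon)}$. The terms $\kappa\langle e,\varphi\rangle$ are therefore $O(\varepsilon)$ by Proposition 6.

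By Hardy's inequality, the other $\kappa$-terms and $\langle H,\nabla\varphi\rangle$ are bounded by

$$C\int_{B(X_i,\varepsilon)}\frac{1+|e|^2}{|x-X_i|^2}\,dx\lesssim\varepsilon+\|\nabla e\|_2^2 .$$

Since $\varepsilon<\ell_i/2$, we have $\langle\nu,\varphi\rangle=-\langle F,\varphi\rangle=O(\varepsilon^2)$. The remaining term of $\mathcal R(\varphi)$ is $O(\eta)$. Integrate in time and use Proposition 6. ∎

It remains to estimate $\int_0^tE_i$ to accuracy $\varepsilon$. The energy estimate alone only shows that this integral is bounded.

## 4. Duality

In Sections 4 and 5, $\kappa=1$. Set

$$L\psi=\partial_s\psi+2(D\psi)\bar u+\Delta\psi .$$

**Lemma 8.** Let $t\le T_*$. Let $\psi\in H^1(0,t;L^2)\cap L^2(0,t;H^2)$ be divergence-free, and let $b_j\in H^1(0,t)$. Suppose that $\psi$ and all $b_j$ vanish at time $t$. Define

$$\Lambda(s)^2=\sum_j\int_{B_j^*}\Big(|\nabla\psi|^2+R^{-2}|\psi-b_j|^2+R^2|\partial_s\psi-\dot b_j|^2\Big),$$

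and assume

$$\int_0^t\Lambda^2\,ds\lesssim\varepsilon,\qquad\sup_s\Big(\|\psi\|_2+\sum_j\int_{B_j^*}|\psi-b_j|^3\Big)\lesssim1.\tag{4.1}$$

Then

$$
\Big|\int_0^t\langle e,L\psi\rangle\,ds\Big|\lesssim\varepsilon+\int_0^t\Big\{|\langle\nu,\psi\rangle|+\int(|e|^2+\omega)|\nabla\psi|\,dx+\frac\eta N\sum_j(|b_j|+|\dot b_j|)\Big\}ds.\tag{4.2}
$$

*Proof.* Let $c_j=\mathcal C_j[\psi-b_j]$ and $c=\sum_jc_j$. Then $\varphi=\psi-c$ is a test field with values $b_j$, and we insert it in (3.3). By (2.8),

$$\|\nabla c\|_2+R^{-1}\|c\|_2\lesssim\Lambda,\qquad\|c\|_2\lesssim\|c\|_3\lesssim1 .$$

The left side of (3.3) is $-\langle e(0),\varphi(0)\rangle=O(\varepsilon)$.

We next bound the terms containing $c$. We have

$$\partial_sc_j=-V_j\cdot\nabla c_j+\mathcal C_j[\partial_s\psi+V_j\cdot\nabla\psi-\dot b_j].$$

In the last term, move the curl onto $e$ and use the bound on $\mathcal A$ in (2.8). This gives $|\langle e,\partial_sc\rangle|\lesssim\|e\|_{H^1}\Lambda$. The viscous and linear convective terms obey the same bound. The quadratic term satisfies

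$$|\langle e\otimes e,\nabla c\rangle|=|\langle e\cdot\nabla e,c\rangle|\lesssim\|\nabla e\|_2^2\|c\|_3 .$$

Finally, $\langle\nu,c\rangle=-\langle F,c\rangle$ and $\langle H,\nabla c\rangle$ are both $O(\varepsilon\Lambda)$. By Proposition 6 and (4.1), all these terms have time integral $O(\varepsilon)$.

The other terms are $\langle e,L\psi\rangle$ and terms bounded by the integrand in (4.2). Here we use $|e||\zeta|+|H|\lesssim|e|^2+\omega$. ∎

**Proposition 9.** For $t\le T_*$,

$$\|e\|_{L^2(0,t;L^2)}\lesssim\varepsilon+\|\eta\|_{L^2(0,t)}.$$

*Proof.* Assume $e\neq0$. Solve the backward linear problem

$$\mathbb PL\psi=e/\|e\|_{L^2(0,t;L^2)},\qquad\operatorname{div}\psi=0,\qquad\psi(t)=0 .$$

Since $\bar u$ is bounded, testing with $\psi-\Delta\psi$ bounds $\psi$ by a constant in $L^\infty H^1\cap L^2H^2\cap H^1L^2$. The left side of (4.2) is then $\|e\|_{L^2(0,t;L^2)}$.

Let $U_j=B(\bar X_j,\sqrt\varepsilon)$. Let $b_j$ and $M_j$ be the means of $\psi$ and $\nabla\psi$ over $U_j$, and put

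$$P_j=b_j+M_j(x-\bar X_j),\qquad m_j=\varepsilon^{-3/4}\|\psi\|_{H^2(U_j)}.$$

The Poincaré and Sobolev inequalities give

$$|b_j|+|M_j|\lesssim m_j,\qquad\sup_{U_j}|\psi-P_j|\lesssim\varepsilon m_j,\qquad\sup_{U_j}|\psi-b_j|\lesssim\sqrt\varepsilon\,m_j .$$

The derivative $\dot b_j$ is the mean of $\partial_s\psi+\bar V_j\cdot\nabla\psi$ over $U_j$. Hence (3.6) gives

$$\frac1N\sum_j(m_j^2+|\dot b_j|^2)\lesssim J^2,\qquad J:=\|\psi\|_{H^2}+\|\partial_s\psi\|_2,\qquad\int_0^tJ^2\lesssim1 .$$

We check (4.1). We have

$$\Lambda^2\lesssim(NR^3)^{2/3}\|\nabla\psi\|_6^2+R\varepsilon\sum_jm_j^2+R^2J^2\lesssim\varepsilon J^2 .$$

The cubic condition follows from $\|\psi\|_3\lesssim1$ and $|b_j|\lesssim\varepsilon^{-1/4}\|\psi\|_6$.

We now bound the right side of (4.2). By (3.4) and the bound on $\psi-P_j$, we have $|\langle\pi_j,\psi\rangle|\lesssim(\eta+\varepsilon)m_j$. With Lemma 5, this gives $|\langle\nu,\psi\rangle|\lesssim(\eta+\varepsilon)J$. Also,

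$$\int(|e|^2+\omega)|\nabla\psi|\lesssim\|e\|_4^2+\|\omega\|_2\lesssim\|e\|_{H^1}^2+\varepsilon .$$

The last term in (4.2) is $O(\eta J)$. Integrate in time and use Proposition 6. ∎

## 5. A test function following one particle

**Proposition 10.** For every $i$ and $t\le T_*$,

$$\Big|\int_0^tE_i\,ds\Big|\lesssim\varepsilon+\|\eta\|_{L^7(0,t)}.$$

*Proof.* **Step 1: construction.** Let $\Gamma_\varepsilon(\sigma,\cdot)=e^{\sigma\Delta}\mathbb P\mu_\varepsilon$. Then

$$|\nabla^k\Gamma_\varepsilon(\sigma,x)|\lesssim(\varepsilon+\sqrt\sigma+|x|)^{-3-k},\qquad\int_0^\infty\Gamma_\varepsilon(\sigma,0)\,d\sigma=0.\tag{5.1}$$

The bound follows from (2.5) when $\sqrt\sigma+|x|\ge4\varepsilon$, and from Fourier inversion otherwise. The identity is $\int\Phi\mu_\varepsilon=0$.

Fix a unit vector $\xi$ and set

$$\beta(s)=\bar u(s,X_i(s)),\qquad Y(s,\sigma)=X_i(s+\sigma)-\int_s^{s+\sigma}\beta,$$

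$$\psi(s,x)=\int_0^{t-s}\Gamma_\varepsilon\big(\sigma,x-Y(s,\sigma)\big)\xi\,d\sigma .$$

Substituting $\tau=s+\sigma$ and differentiating in $s$ gives

$$\partial_s\psi+\beta\cdot\nabla\psi+\Delta\psi=-\mathbb P[\mu_\varepsilon(\cdot-X_i)\xi].$$

Since $2(D\psi)\beta=\beta\cdot\nabla\psi+\nabla(\beta\cdot\psi)$, it follows that

$$\langle e,L\psi\rangle=-\xi\cdot E_i+2\langle e,(D\psi)(\bar u-\beta)\rangle.\tag{5.2}$$

Write $r=\varepsilon+|x-X_i(s)|$. We have $|Y-X_i(s)|\lesssim\sigma\lesssim\sqrt\sigma$ and $|\partial_sY|\lesssim1$. Thus $|\nabla^k\Gamma_\varepsilon(\sigma,x-Y)|\lesssim(r+\sqrt\sigma)^{-3-k}$, and

$$|\nabla^k\psi|\lesssim\min(r^{-1-k},r^{-3-k}),\qquad|\partial_s\psi|\lesssim(r+\sqrt{t-s})^{-3}+r^{-2}.\tag{5.3}$$

At the particle itself, the cancellation in (5.1) gives the better bound

$$|\psi(s,X_i)|\lesssim\int_{t-s}^\infty\frac{d\sigma}{(\varepsilon+\sqrt\sigma)^3}+\int_0^T\frac{\sigma\,d\sigma}{(\varepsilon+\sqrt\sigma)^4}\lesssim\frac1{\varepsilon+\sqrt{t-s}}+\log N.\tag{5.4}$$

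Since $|\bar u-\beta|\lesssim r$, the field $(D\psi)(\bar u-\beta)$ is bounded in $L^2$. By Proposition 9, the last term in (5.2) has time integral $O(\varepsilon+\|\eta\|_{L^2(0,t)})$.

It therefore suffices to estimate $\int_0^t\langle e,L\psi\rangle$. We apply Lemma 8 with

$$b_i=0,\qquad b_j(s)=\psi(s,X_j(s))\quad(j\ne i).$$

**Step 2: verification of (4.1).** By (5.3) and $d_{ij}\ge\varepsilon$,

$$
\begin{aligned}
\Lambda^2&\lesssim R^3\Big(\varepsilon^{-4}+\sum_{j\ne i}d_{ij}^{-4}\Big)+R|\psi(s,X_i)|^2+NR^5\varepsilon^{-6}\\
&\lesssim N^{-3}\varepsilon^{-4}+N^{-2}\varepsilon^{-5/3}S_i+N^{-1}|\psi(s,X_i)|^2+N^{-4}\varepsilon^{-6}.
\end{aligned}
$$

By (5.4), $\int_0^t|\psi(s,X_i)|^2ds\lesssim\log^2N$. Together with (H2) and $N^{-1}\le\varepsilon^{15/8}$, this gives $\int_0^t\Lambda^2\lesssim\varepsilon$.

Also $\|\psi\|_2\lesssim1$ by (5.3), and the cubic sum is $O(NR^3\varepsilon^{-3})=O(1)$.

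**Step 3: the last two terms in (4.2).** Hardy's inequality gives $\int|e|^2|\nabla\psi|\lesssim\|\nabla e\|_2^2$. Integration over each ball $B(X_j,\ell_j)$ gives

$$\int\omega|\nabla\psi|\lesssim R\log N+R\ell^2\sum_{j\ne i}d_{ij}^{-2}\lesssim\varepsilon S_i.\tag{5.5}$$

Next, $(d_{ij}+\sqrt{t-s})^{-3}\le d_{ij}^{-4/3}(t-s)^{-5/6}$. So (5.3), (2.3) and (2.4) give

$$\frac1N\sum_j(|b_j|+|\dot b_j|)\lesssim S_i^{6/7}+(t-s)^{-5/6}.\tag{5.6}$$

**Step 4: the term $\langle\nu,\psi\rangle$.** Write $\psi=\psi_1+\psi_2$, where $\psi_1$ is the part of the defining integral with $\sigma\le\ell^2$. Then

$$|\psi_1|\lesssim\min(r^{-1},\varepsilon r^{-7/3}),\qquad|\nabla^k\psi_2|\lesssim(\ell+r)^{-1-k}.$$

Separating $F$, particle $i$ and the other particles gives

$$|\langle\nu,\psi_1\rangle|\lesssim\varepsilon+\frac1{N\ell_i}+\frac\varepsilon N\sum_{j\ne i}d_{ij}^{-7/3}.$$

The second bound of (3.5) gives

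$$|\langle\pi,\psi_2\rangle|\lesssim\frac1N\sum_j\Big(\frac\eta{(\ell+d_{ij})^2}+\frac{\ell^2}{(\ell+d_{ij})^3}\Big).$$

Lemma 5 gives $|\langle G,\psi_2\rangle|\lesssim\int_{\ell^2}^T\|e^{\sigma\Delta}\mathbb PG(s)\|_\infty d\sigma\lesssim\varepsilon$. By (2.3), altogether

$$|\langle\nu,\psi\rangle|\lesssim\varepsilon S_i+\eta S_i^{6/7}.\tag{5.7}$$

**Step 5: conclusion.** By (H2) and Proposition 6, the right side of (4.2) is at most

$$C\varepsilon+C\int_0^t\eta(s)\big(S_i(s)^{6/7}+(t-s)^{-5/6}\big)ds .$$

The weight in parentheses is bounded in $L^{7/6}(0,t)$, by (H2) and because $35/36<1$. Hölder's inequality finishes the proof. ∎

## 6. Proof of Theorem 1

It suffices to prove

$$\eta(t)\lesssim\varepsilon+\|\eta\|_{L^7(0,t)}\qquad(t\le T_*).\tag{6.1}$$

Indeed, Gronwall's lemma applied to $\eta^7$ then gives $\eta(T_*)\le C\varepsilon$. For large $N$ this is less than $d/4$, so $T_*=T$ by continuity. There is no contact, since $|X_i-X_j|\ge d/2>2R$. The bounds on $u-\bar u=e+\zeta$ follow from (3.1) and Propositions 6 and 9.

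**The case $\kappa=1$.** Inequality (6.1) follows from Lemma 7, Proposition 10 and $|X_i-\bar X_i|\le\int_0^t\eta$.

**The case $\kappa=0$.** Let $\Phi_\varepsilon=\int_0^\infty\Gamma_\varepsilon\,d\sigma$. This matrix field is even and symmetric, and $\Phi_\varepsilon(0)=0$. Take

$$\psi=\Phi_\varepsilon(x-X_i(s))\xi,\qquad b_j=\psi(s,X_j),\qquad\varphi=\psi-\sum_j\mathcal C_j[\psi-b_j]$$

in (3.3). Then $b_i=0$, $\langle\nabla e,\nabla\psi\rangle=\xi\cdot E_i$, and $|\nabla^k\psi|\lesssim r^{-1-k}$.

The corrections $\mathcal C_j$ contribute $O(\varepsilon)$, by the same bounds as in Lemma 8 and Step 2 above. Only their viscous and residual terms now occur. Estimates (5.5) and (5.6) are unchanged.

In the proof of (5.7), the integral defining $\psi_2$ now extends to $\sigma=\infty$. Its part with $\sigma\ge1$ is bounded in $C^2$. Since $G$ is supported in a fixed ball, the pairing of this part with $G$ is $O(\|G\|_{H^{-2}})=O(\varepsilon)$. So (5.7) also holds.

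The only new term is the boundary term $\frac1N\sum_jy_j(t)\cdot b_j(t)$. Combining with Lemma 7, we obtain at time $t$

$$y_i+\frac1N\sum_j\Phi_\varepsilon(X_i-X_j)y_j=q_i,\qquad\max_i|q_i|\lesssim\varepsilon+\|\eta\|_{L^7(0,t)}.\tag{6.2}$$

To invert this system, fix $\delta>0$ and put $\Phi^\delta=\int_\delta^\infty\Gamma\,d\sigma$. This kernel is bounded by $C\delta^{-1/2}$, and its Fourier transform is positive semidefinite. By (2.5) and (5.1),

$$|\Phi_\varepsilon(x)-\Phi^\delta(x)|\lesssim\delta^{1/6}|x|^{-4/3}+\varepsilon/\delta\qquad(x\ne0).$$

By (2.4), the block matrix $N^{-1}(\Phi_\varepsilon-\Phi^\delta)(X_i-X_j)$ has absolute row and column sums at most

$$C\big(\delta^{1/6}+\varepsilon/\delta+N^{-1}\delta^{-1/2}\big).$$

Choose $\delta$ small and then $N$ large so that this is at most $\frac12$.

Write $|y|_2^2=\frac1N\sum_i|y_i|^2$ and $|y|_\infty=\max_i|y_i|$. Pair (6.2) with $y$. Positivity of $\Phi^\delta$ and Schur's test give $|y|_2\le2|q|_\infty$. Returning to (6.2),

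$$\tfrac12|y|_\infty\le|q|_\infty+C\delta^{-1/2}|y|_2\lesssim|q|_\infty .$$

This proves (6.1), and Theorem 1. ∎

## 7. Proof of Theorem 2

Now $\varepsilon=N^{-8/15}$ and $\ell=N^{-2/5}$. "With high probability" means with probability tending to one. The maps $\mathsf Z_t$, $t\le T$, are uniformly bi-Lipschitz. Put

$$\operatorname{sep}(z,z')=\min_{t\le T}|\mathsf X_t(z)-\mathsf X_t(z')| .$$

**Lemma 11.**

(a) For $z\ne z'$ and $\beta>0$, the set $\{t\le T:|\mathsf X_t(z)-\mathsf X_t(z')|\le\beta\}$ is covered by $C$ intervals of length $C\beta/|z-z'|$.

(b) For $0<\beta\le\alpha$ and any $z,z'\in\mathbb R^6$,

$$\big|\{y\in B(z,\alpha):\operatorname{sep}(y,z')\le\beta\}\big|\lesssim\beta^2\alpha^4 .$$

*Proof.* (a) Let $\gamma=\mathsf X_t(z)-\mathsf X_t(z')$ and $w=|z-z'|$. Then $|\gamma|+|\dot\gamma|\ge cw$ and $|\ddot\gamma|\le Cw$. The claim is trivial if $\beta\ge cw/2$.

Otherwise $|\dot\gamma|\ge cw/2$ on the set in question. If two of its points $t,t'$ are closer than a small fixed constant, Taylor's formula gives $2\beta\ge cw|t-t'|/4$. This proves (a).

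(b) Let $w=|z-z'|+\alpha$, and let $y$ belong to the set. At a time realizing $\operatorname{sep}(y,z')$, we have $|\mathsf X_t(z)-\mathsf X_t(z')|\lesssim\alpha$. By (a), or trivially if $|z-z'|\le\alpha$, such times lie in $C$ intervals of length $C\alpha/w$.

Choose a $(\beta/w)$-net of these intervals with $O(\alpha/\beta)$ points. The trajectories of $y$ and $z'$ have relative speed $O(w)$. So at some time in the net,

$$\mathsf Z_t(y)\in B(\mathsf X_t(z'),C\beta)\times B(\mathsf V_t(z),C\alpha).$$

Each such condition defines a set of $y$ of measure $O(\beta^3\alpha^3)$. ∎

**Step 1: stratification.** Partition $\mathbb R^6$ into cubes $Q$ of side $\lambda=N^{-1/9}$. There are $M\lesssim N^{2/3}$ cubes with $p_Q=\int_Qf_0>0$. Let $n_Q=\lfloor Np_Q\rfloor$ and $f_Q=f_01_Q/p_Q$.

In each cube, keep the first $n_Q$ sample points and discard the others. If there are too few, add independent points with law $f_Q$. Finally add $n_*=N-\sum_Qn_Q\le M$ independent *residual* points with law $n_*^{-1}\sum_Q(Np_Q-n_Q)f_Q$.

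The expected number of replaced points is at most

$$M+\sum_Q\sqrt{Np_Q}\lesssim N^{5/6}.$$

After relabelling, the new points $z_1,\dots,z_N$ are independent, and their laws sum to $Nf_0$. Hence the expected sum of a nonnegative function over $k$-tuples of distinct points is at most $N^k$ times its integral against $f_0^{\otimes k}$.

**Step 2: discrepancy.** For $t\le T$, $x\in\mathbb R^3$ and $\sigma=r^2\in[\ell^2/2,4]$, let

$$\phi(z)=\sigma\,\mathcal G_\sigma(x-\mathsf X_t(z))\,\big(1,\ \mathsf V_t(z)-\bar u(t,\mathsf X_t(z))\big).$$

For $z$ in a bounded set and $k=0,1$,

$$|\nabla^k\phi(z)|\lesssim r^{-1-k}\exp\big(-|x-\mathsf X_t(z)|^2/8\sigma\big).\tag{7.1}$$

We bound the variance of $\frac1N\sum_j\phi(z_j)$, using that $\rho$ is bounded. If $r\le\lambda$, it is at most $N^{-1}\int|\phi|^2f_0\lesssim r/N$. If $r\ge\lambda$, compare $\phi$ at each non-residual point with its value at the centre of the cube. The variance is then at most

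$$C\frac{\lambda^2}{Nr}+C\frac M{N^2r^2}.$$

In both cases it is $O(N^{-10/9})$. Each summand is $O(1/(N\ell))=O(N^{-3/5})$. By Bernstein's inequality [18],

$$\Big|\frac1N\sum_j\phi(z_j)-\int\phi f_0\Big|\lesssim N^{-5/9}\log N\tag{7.2}$$

outside an event of probability $Ce^{-c\log^2N}$.

The left side of (7.2) is Lipschitz in $(t,x,\sigma)$, with a constant polynomial in $N$, and it is negligible for $|x|\ge\log N$. A union bound over a net of polynomial size shows that, with high probability, (7.2) holds for all $(t,x,\sigma)$.

**Step 3: singular sums.** Define

$$\Theta(z,z')=\int_0^T\max\big(|\mathsf X_t(z)-\mathsf X_t(z')|,\varepsilon\big)^{-7/3}dt .$$

Since $\rho$ is bounded, $\int\Theta(z,z')f_0(z')\,dz'\lesssim1$. Lemma 11(a) and the layer-cake formula give

$$\Theta(z,z')\lesssim\max(\operatorname{sep}(z,z'),\varepsilon)^{-4/3}\,|z-z'|^{-1}.$$

Consider pairs $i\neq j$ of either of the following kinds:

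* $|z_i-z_j|\le N^{-0.34}$;
* $|z_i-z_j|\le N^{-0.27}$ and $\operatorname{sep}(z_i,z_j)\le N^{-0.48}$.

By boundedness of $f_0$ and Lemma 11(b), their expected number is $O(N^{-0.04})$. So with high probability there are none, and then

$$\Theta(z_i,z_j)\le C\max\big(N^{0.64+0.34},N^{32/45+0.27}\big)\le N^{0.99}\qquad(i\ne j).$$

Conditionally on $z_i$, the variables $\min(\Theta(z_i,z_j),N^{0.99})$, $j\ne i$, are independent, and their means sum to $O(N)$. By Bernstein's inequality, their sum exceeds $CN$ with probability at most $\exp(-N^{0.01})$, if $C$ is large. Thus, with high probability,

$$\max_i\frac1N\sum_{j\ne i}\Theta(z_i,z_j)\lesssim1.\tag{7.3}$$

**Step 4: moving the bad points.** Call $i\ne j$ *neighbours* if $\operatorname{sep}(z_i,z_j)\le\varepsilon\log^2N$. Call a point *bad* if it has a neighbour.

By Lemma 11(b), the expected number of points with at least $k$ neighbours is at most $N(CN^{-1/15}\log^4N)^k$. Take $k=16$ and $k=1$. With high probability, every point has at most 15 neighbours, and the fraction of bad points is at most

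$$\theta=N^{-1/15}\log^5N .$$

Treat the bad points one at a time. Move $z_i$ within $B(z_i,Ad)$ so that its separation from the current position of each of its neighbours exceeds $d$. By Lemma 11(b), the forbidden set has measure at most $15Cd^2(Ad)^4$. This is less than $|B(z_i,Ad)|$ if the constant $A$ is large, so the move is possible.

**Step 5: verification.** Neighbouring pairs now satisfy (H1). All other pairs have separation at least $\varepsilon\log^2N-CAd\ge d$. So (H1) holds.

At every time, the old distance between two trajectories is at most the new distance plus $CAd$. It is therefore at most a constant times the new distance. The new distance is also at least $\varepsilon$. Hence (7.3) implies (H2).

For $\sigma\le1$, (7.1) shows that the moves change $\frac1N\sum_j\phi(z_j)$ by at most

$$\frac{Cd}{Nr^2}\sum_{j\text{ bad}}e^{-|x-\mathsf X_t(z_j)|^2/16\sigma}\lesssim d\min\Big(\frac\theta{r^2},\ r+\frac{N^{-5/9}\log N}r\Big)\lesssim d\,\theta^{1/3}.$$

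The first entry of the minimum counts the bad points. The second uses the density component of (7.2) at $4\sigma$. Since

$$d\,\theta^{1/3}\le N^{-5/9}\log^3N=o(\varepsilon/\log^2N),$$

this and (7.2) give (H3).

Take $\Omega_i(0)=0$ and, if $\kappa=1$, $u(0)=u^a(0)$. Then (3.1) gives (H0).

With high probability, at most $N^{6/7}+\theta N\le N^{0.94}$ points have been changed. The construction also gives

$$W_1(f_N(0),f_0)\lesssim\lambda+M/N+d\lesssim N^{-1/9}.$$

Theorem 1 completes the proof. ∎
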